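# Local cliques and independent sets: two problems of Erdős and Hajnal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose every $\log^2 n$ vertices of an $n$-vertex graph contain an independent set of size $\log n$. We show that the least possible independence number of such a graph is $\Theta(\log^2 n/\log\log n)$, closing a gap left by Alon and Sudakov.

We also prove the conjecture of Erdős and Hajnal that, for large $n$, no $n$-vertex graph has both a clique and an independent set of size $\log n$ in every set of $\log^3 n$ vertices. The least set size for which such a graph exists lies between $\exp((\log\log n)^{3/2-o(1)})$ and $\exp(O((\log\log n)^2))$.

## 1. Introduction

Logarithms are natural unless a base is shown. We omit rounding in expressions such as $f(n,\log^2 n,\log n)$. The following functions come from questions of Erdős and Hajnal [7].

- $f(n,s,t)$ is the least independence number of an $n$-vertex graph in which every $s$ vertices contain an independent set of size $t$.
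- $m(n,r)$ is the least $m$ such that some $n$-vertex graph has both a clique and an independent set of size $r$ in every set of $m$ vertices.

### Previous results

Alon and Sudakov [3, Theorem 2.2] proved that $f(n,s,t)=\Omega(t\log(n/s)/\log(s/t))$ for $2t\le s<n/2$. Together with $f\ge t$, this gives
$$f(n,s,t)=\Omega\left(\frac{t\log(n/t)}{\log(s/t)}\right).\tag{1}$$
They proved a matching upper bound [3, Theorem 2.4] when $s\le e^{2t}$ and one of the following holds for a fixed $\gamma>0$:

- $(s/t)^{1-\gamma}\ge\log n$;
- $s/t=\Omega(\log n)$ and $t\ge \exp(\log^\gamma n)$.

This determines the order of $f(n,\log^3 n,\log n)$. For the other case asked by Erdős and Hajnal, they obtained
$$\Omega(\log^2 n/\log\log n)\le f(n,\log^2 n,\log n)\le O(\log^2 n).$$
The later improvements of Bucić and Sudakov [5] concern fixed $s$ and $t$.

Erdős and Hajnal conjectured that $m(n,\log n)>\log^3 n$. Alon and Sudakov asked whether $m(n,\log n)\le\log^{100}n$. To my knowledge, the best previous bounds are
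$$\Omega\left(\frac{\log^3 n}{\log\log n}\right)\le m(n,\log n)\le 2^{2^{(\log\log n)^{1/2+o(1)}}}.$$
The lower bound is from [3], and the upper bound is due to Alon, Bucić and Sudakov [2].

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $t<s\le n$ be positive integers and put $M=\min\{t,s/t\}$. If $M\ge C$ and $(s/t)\log M\ge C\log(en/s)$, then
$$f(n,s,t)\le C\,\frac{t\log(n/t)}{\log M}.$$

This matches (1) whenever $t\ge(s/t)^{\gamma}$ for a fixed $\gamma>0$. Take $t=\log n$, and use Theorem 1 for $s\le\log^3 n$ and [3, Theorem 2.4] for larger $s$. For an absolute constant $C'$ we get
$$f(n,s,\log n)=\Theta\left(\frac{\log^2 n}{\log s}\right)\qquad\text{for all }\quad C'\frac{\log^2 n}{\log\log n}\le s<\frac n2 .$$
In particular,
$$f(n,\log^2 n,\log n)=\Theta\left(\frac{\log^2 n}{\log\log n}\right).$$
The range of $s$ is best possible up to the value of $C'$. Indeed, [3, Theorem 2.1] gives $f=\Omega(kn^{1/k})$ when $k=\lfloor s/(t-1)\rfloor\le2\log n$. For $s\le \log^2 n/(2\log\log n)$, this is at least $(\log n)^{3-o(1)}$.

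**Theorem 2.** There is an absolute constant $c>0$ such that, for all large $n$ and all integers $r$ with $\log n\le r\le\exp((\log n)^{1/10})$,
$$m(n,r)\ge\exp\left(c\sqrt{\log\log n}\,\frac{\log r}{\log\log r}\right).$$

**Theorem 3.** For all integers $n,r\ge2$,
$$m(n,r)\le\left(2000\lceil\log_2 n\rceil^3r^4\right)^{\lceil\log_2 r\rceil}.$$

Together these give
$$\exp\left(c\,\frac{(\log\log n)^{3/2}}{\log\log\log n}\right)\le m(n,\log n)\le\exp\left(O\big((\log\log n)^2\big)\right).$$
The lower bound exceeds every fixed power of $\log n$. It therefore proves the conjecture of Erdős and Hajnal stated above, and answers the question of Alon and Sudakov in the negative. The correct exponent of $\log\log n$, between $3/2$ and $2$, remains open.

The three proofs are independent of each other, and notation is local to each section. We use the minimax theorem and the standard Chernoff bounds (see [4]). For a sum $Z$ of independent indicators, these bounds say:

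- If $\mathbb EZ\le\mu$, then $\Pr(Z\ge2\mu)\le e^{-\mu/3}$, and $\Pr(Z\ge a)\le(e\mu/a)^a$ for every $a>0$.
- If $\mathbb EZ=\mu$, then $\Pr(Z\le\mu/2)\le e^{-\mu/8}$.

## 2. Proof of Theorem 1

We use a binomial random graph. Its $s$-vertex subgraphs need not be locally sparse, so we treat separately the edges that lie in many triangles. The next lemma uses the random independent set method of Shearer [11] and Alon [1], in the hard-core form of Davies, Jenssen, Perkins and Roberts [6].

**Lemma 4.** Let $2\le R\le d$, and let $H$ be a graph on $N$ vertices with maximum degree at most $d$. Call an edge *heavy* if its ends have more than $d/R$ common neighbours. If every vertex lies in at most $\Delta$ heavy edges, then
$$\alpha(H)\ge \frac{N}{\Delta+26d/\log R}.$$

*Proof.* Put $\lambda=R/d\le1$. Choose an independent set $I$ with probability proportional to $\lambda^{|I|}$. For a vertex $v$, let $A_v$ be its set of neighbours along heavy edges, and let $B_v$ be the set of its other neighbours. We claim that
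$$\mathbb E\left[|I\cap A_v|+\frac{2d}{\sqrt R}\mathbf 1_{v\in I}+\frac{24}{\log R}|I\cap B_v|\right]\ge1.\tag{2}$$

Condition on $J=I\setminus(B_v\cup\{v\})$. If $J$ meets $A_v$, the first term is at least $1$. Otherwise, let $F$ be the set of vertices of $B_v$ with no neighbour in $J$. Let $Z=\sum\lambda^{|I'|}\ge1$, where the sum is over independent subsets $I'$ of $F$. Then $v\in I$ with conditional probability $\lambda/(\lambda+Z)\le1/2$.

If $\lambda|F|\le\frac12\log R$, then $Z\le\sqrt R$. This probability is then at least $\lambda/(2\sqrt R)$, so the second term has conditional expectation at least $1$.

Suppose instead that $\lambda|F|>\frac12\log R$. The graph $H[F]$ has maximum degree at most $1/\lambda$. Given also that $v\notin I$, each vertex of $F$ therefore lies in $I$ with probability at least
$$\lambda(1+\lambda)^{-1-1/\lambda}\ge\lambda/(2e).$$
Thus $\mathbb E(|I\cap B_v|\mid J)\ge\lambda|F|/(4e)\ge(\log R)/24$. This proves (2).

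Sum (2) over $v$ and use $\sqrt R\ge\log R$. We obtain $N\le(\Delta+26d/\log R)\,\mathbb E|I|$. ∎

To prove Theorem 1, put
$$k=\frac st,\qquad R=M^{1/3},\qquad d=\frac{k\log R}{104},\qquad p=\frac d{40s}=\frac{\log R}{4160\,t}.$$
If $C$ is large, then $R$ is large, $R\le d$, $p<1$ and $d\ge32\log(en/s)$. Let $G=G(n,p)$. Call an $s$-set $S$ *bad* if one of the following holds:

(i) $G[S]$ has more than $sd/8$ edges.

(ii) Some induced subgraph $H_0$ of $G[S]$ has maximum degree at most $d$ and more than $sk/32$ heavy edges, with common neighbours counted in $H_0$.

**Bad sets are unlikely.** Fix $S$. The expected number of edges in $S$ is at most $sd/80$. So (i) has probability at most $(e/10)^{sd/8}\le e^{-sd/8}$.

Suppose (ii) holds. Sample $x=\lceil sR/d\rceil\le2sR/d$ vertices of $H_0$ uniformly and independently. The ends of any heavy edge have a common neighbour in the sample with probability at least $1-1/e$. Hence some set $X$ of at most $x$ vertices of $H_0$ contains a common neighbour of the ends of each of at least $sk/64$ edges of $H_0$.

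Let $F$ be the set of edges of $H_0$ meeting $X$, so $|F|\le xd\le2sR$. Let $P(X,F)$ be the set of pairs outside $F$ that have a common $F$-neighbour in $X$. Then $|P(X,F)|\le xd^2/2\le sRd$. The graph $G$ contains $F$ and at least $sk/64-2sR\ge sk/100$ pairs of $P(X,F)$.

For fixed $X$ and $F$ with $|P(X,F)|\le sRd$, this event has probability at most
$$p^{|F|}\left(\frac{100eRdp}{k}\right)^{sk/100}\le p^{|F|}\left(\frac{R\log^2R}{t}\right)^{sk/100}\le p^{|F|}R^{-sk/100},$$
where we used $t\ge R^3$. There are at most $2^s$ choices of $X$. For each of them, $\sum_Fp^{|F|}\le(1+p)^{xs}\le e^{sR/20}$. Since $k\ge R^3$, the probability of (ii) is at most
$$\exp\left(sR-\frac{sk\log R}{100}\right)\le e^{-sd/8}.$$
So the probability that some set is bad is at most $2(en/s)^se^{-sd/8}<1/2$.

**A set that is not bad contains an independent $t$-set.** Let $S$ be such a set. Delete the vertices of degree greater than $d$ in $G[S]$. There are at most $s/4$ of them. From the remaining graph, delete the vertices in more than $k/4$ heavy edges. Again there are at most $s/4$. Deleting vertices creates no heavy edges, so Lemma 4 gives
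$$\alpha(G[S])\ge\frac{s/2}{k/4+26d/\log R}=t.$$

**The independence number of $G$.** Put $a=\lceil4p^{-1}\log(np)\rceil+1$. Since $np\ge d/40$ is large,
$$\Pr(\alpha(G)\ge a)\le\left(\frac{en}{a}e^{-p(a-1)/2}\right)^a\le(np)^{-a}<\frac12.$$
Also $np\le(n/t)^2$, so $a=O(t\log(n/t)/\log M)$. With positive probability $G$ has no bad set and $\alpha(G)<a$. This proves Theorem 1. ∎

## 3. Proof of Theorem 3

Alon, Bucić and Sudakov [2] alternate lexicographic powers with random perturbations. Our construction builds on that idea, but makes a very small perturbation after every doubling of the vertex set. We colour edges red and non-edges blue.

Put
$$B=\lceil\log_2 n\rceil,\qquad p=\frac1{10Br^2},\qquad K=\frac{10}{p^2},\qquad A=2KB=2000B^3r^4.$$
It suffices to colour the pairs of $V=\{0,1\}^B$, since we may then keep any $n$ vertices.

For each level $\ell\in\{1,\dots,B\}$, consider every unordered pair of distinct strings in $\{0,1\}^\ell$. Independently, mark it red with probability $p$, mark it blue with probability $p$, and otherwise leave it unmarked.

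A pair $x,y\in V$ is *marked at level $\ell$* if its prefixes of length $\ell$ are distinct and form a marked pair. Give $xy$ the colour of its mark at the largest such level. If it has no mark, colour it red.

**Claim.** With positive probability the following holds for every colour, every level $\ell$, and every set of $K$ vertices with distinct prefixes of length $\ell$:

(a) At least $\frac p2\binom K2$ pairs are marked with that colour at level $\ell$.

(b) At most $4Bp^2\binom K2$ pairs are marked with that colour at level $\ell$ and also marked at a larger level.

*Proof.* Within such a set, the marks of different pairs at levels at least $\ell$ are independent. So (a) fails with probability at most $\exp(-p\binom K2/8)\le e^{-3BK}$.

A pair is counted in (b) with probability at most $2Bp^2$. So (b) fails with probability at most $\exp(-2Bp^2\binom K2/3)\le e^{-3BK}$. The total failure probability is at most $4B\,2^{BK}e^{-3BK}<1$. ∎

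Fix such a marking. We show by induction on $j\le\lceil\log_2r\rceil$ that every set $S$ of at least $A^j$ vertices contains a red clique of size $2^j$. The argument for blue is identical. The case $j=0$ is trivial, so let $j\ge1$.

Call a string *popular* if it is a prefix of at least $A^{j-1}$ members of $S$. We first show that some level $\ell$ has at least $K$ popular strings. For $j=1$, take $\ell=B$.

For $j\ge2$, the empty string is popular and no string of length $B$ is popular. Each member of $S$ thus has a shortest unpopular prefix, which extends a popular string by one bit. If every level had fewer than $K$ popular strings, there would be at most $2KB$ such prefixes. This would give $|S|<2KB\cdot A^{j-1}=A^j$, a contradiction.

Take distinct popular strings $\sigma_1,\dots,\sigma_K$ of length $\ell$. By induction, for each $i$ there is a red clique $C_i\subseteq S$ of size $2^{j-1}<r$ whose members have prefix $\sigma_i$. By (a), at least $\frac p2\binom K2$ pairs $\sigma_i\sigma_{i'}$ are marked red.

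Suppose that, for each of these pairs, some pair in $C_i\times C_{i'}$ is marked at a level larger than $\ell$. Choose one vertex from each $C_i$, uniformly and independently. The expected number of pairs counted in (b) is then at least
$$\frac{p}{2r^2}\binom K2=5Bp^2\binom K2,$$
which contradicts (b).

So some red-marked pair $\sigma_i\sigma_{i'}$ has no later mark on $C_i\times C_{i'}$. Then $C_i\cup C_{i'}$ is a red clique of size $2^j$. This proves Theorem 3. ∎

## 4. Proof of Theorem 2

Fix any red-blue colouring of the pairs of an $n$-set $V$. We must find a large set with no $r$-clique in one of the two colours.

The main step is Proposition 8. It produces $Q$ large sets across which, in one colour, the expected density of $h$-cliques is $e^{-\Omega(h^2)}$, up to a negligible error. This lets us repeatedly multiply the size of a set by $Q$ while multiplying the bound on its clique number by only $h$.

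Fix an integer $k\ge2$ and a real $\varepsilon\in(0,1)$, both to be chosen in Section 4.4. Put
$$Q=2^k,\qquad T=\binom Q2,\qquad \eta=\frac{\varepsilon^3}8,\qquad\lambda=\frac{24}\eta,\qquad R=\lambda^{Q^{2k+2}},\qquad\kappa=e^{-1/25}.$$
For a nonempty set $X$, write
$$\mu_X(C)=\frac{|C\cap X|}{|X|},\qquad \rho_X(C)=\mu_X(C)^{1/3}.$$
For disjoint sets $C,D$, let $d_{\rm red}(C,D)$ and $d_{\rm blue}(C,D)$ be the proportions of red and blue pairs in $C\times D$. Both are defined to be $0$ if $C$ or $D$ is empty.

### 4.1 Shields

Let $X,Y\subseteq V$ be disjoint. A *red shield* on $(X,Y)$ is a random pair of nonempty sets $X'\subseteq X$, $Y'\subseteq Y$ such that, for all fixed $C,D\subseteq V$,
$$\mathbb E\Big[d_{\rm red}(C\cap X',D\cap Y')\,\mathbf 1\{\mu_{X'}(C)\ge\eta,\ \mu_{Y'}(D)\ge\eta\}\Big]\le\frac23.\tag{3}$$
Blue shields are defined in the same way. A random pair has *loss* $\Lambda$ if always $|X'|\ge|X|/\Lambda$ and $|Y'|\ge|Y|/\Lambda$.

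A mixture of red shields is a red shield. A red shield on a pair of subsets of $X$ and $Y$ is also a red shield on $(X,Y)$.

The next lemma is a minimax argument in the spirit of Ko's tournament argument [10].

**Lemma 5.** If $|X|,|Y|\ge\lambda$, then $(X,Y)$ has a red shield or a blue shield with loss $\lambda$.

*Proof.* Let $\mathcal R$ be the set of pairs $(C,D)$ with $C\subseteq X$, $D\subseteq Y$, $|C|\ge|X|/\lambda$ and $|D|\ge|Y|/\lambda$. Consider the symmetric matrix indexed by $\mathcal R$ with entries $d_{\rm red}(C\cap C',D\cap D')$.

By the minimax theorem, there is a random $(X',Y')\in\mathcal R$ such that $\mathbb E\,d_{\rm red}(C\cap X',D\cap Y')$ is either at most $1/2$ for all $(C,D)\in\mathcal R$, or at least $1/2$ for all $(C,D)\in\mathcal R$. In the second case the expected blue density is always at most $1/2$, because $d_{\rm red}+d_{\rm blue}\le1$. Exchanging colours if necessary, assume the first case holds.

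We verify (3) for arbitrary $C,D$. We may assume $C\subseteq X$ and $D\subseteq Y$. Independently of $(X',Y')$, choose uniformly random sets $P\subseteq X$ and $P'\subseteq Y$ of sizes $\lceil|X|/\lambda\rceil$ and $\lceil|Y|/\lambda\rceil$. Then $(C\cup P,D\cup P')\in\mathcal R$. On the event in the indicator of (3),
$$d_{\rm red}(C\cap X',D\cap Y')\le d_{\rm red}\big((C\cup P)\cap X',(D\cup P')\cap Y'\big)+\frac{\mu_{X'}(P)+\mu_{Y'}(P')}{\eta}.$$
Both $\mu_{X'}(P)$ and $\mu_{Y'}(P')$ have expectation at most $2/\lambda$. So the left side of (3) is at most $1/2+4/(\lambda\eta)=2/3$. ∎

**Lemma 6.** Suppose every pair $X_0\subseteq X$, $Y_0\subseteq Y$ with $|X_0|\ge\eta|X|$ and $|Y_0|\ge\eta|Y|$ has a red shield with loss $\Lambda$. Then $(X,Y)$ has a red shield $(X',Y')$ with loss $\Lambda/\eta$ such that, for all $C,D\subseteq V$,
$$\mathbb E\rho_{X'}(C)\le\rho_X(C)+\varepsilon,\qquad\mathbb E\rho_{Y'}(D)\le\rho_Y(D)+\varepsilon,\tag{4}$$
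and, with $\delta=d_{\rm red}(C\cap X',D\cap Y')$,
$$\mathbb E\left[\rho_{X'}(C)\rho_{Y'}(D)\,\frac{2+\delta^{1/3}}3\right]\le\kappa\,\rho_X(C)\rho_Y(D)+\varepsilon.\tag{5}$$

*Proof.* The laws of red shields on $(X,Y)$ with loss $\Lambda/\eta$ form a nonempty compact convex set. Choose such a shield and $\tau\in[0,1]$, with $\tau$ as large as possible, subject to
$$\tau\,\mathbb E\mu_{X'}(\{x\})\le\frac1{|X|}\quad(x\in X),\qquad\tau\,\mathbb E\mu_{Y'}(\{y\})\le\frac1{|Y|}\quad(y\in Y).$$
Equality holds for at most $\tau|X|$ vertices of $X$ and at most $\tau|Y|$ vertices of $Y$. If $\tau<1-\eta$, the remaining vertices carry a red shield with loss $\Lambda$. Mixing in a small multiple of it would increase $\tau$. Hence $\tau\ge1-\eta$.

Put $\xi=\mu_{X'}(C)$ and $\zeta=\mu_{Y'}(D)$. We have shown that $\mathbb E\xi\le\mu_X(C)/(1-\eta)$ and $\mathbb E\zeta\le\mu_Y(D)/(1-\eta)$. Since $(1-\eta)^{-2/3}\le1+\eta$, Hölder's inequality gives (4), and also
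$$\mathbb E(\xi\zeta)^{1/3}\le\rho_X(C)\rho_Y(D)+\eta.$$

Let $\delta^*$ be the random variable inside the expectation in (3). Then $(\xi\zeta\delta)^{1/3}\le(\xi\zeta\delta^*)^{1/3}+\eta^{1/3}$. By Hölder's inequality again,
$$\mathbb E(\xi\zeta\delta)^{1/3}\le(2/3)^{1/3}\rho_X(C)\rho_Y(D)+\eta+\eta^{1/3}.$$
Now (5) follows from $\eta+\eta^{1/3}\le\varepsilon$ and $(2+(2/3)^{1/3})/3<0.96<\kappa$. ∎

### 4.2 Shields of a single colour

Call a family of disjoint nonempty sets $W_1,\dots,W_q$ *$\Lambda$-red* if the following holds for all $a\ne b$: every pair $X\subseteq W_a$, $Y\subseteq W_b$ with $|X|\ge\Lambda^{-2T}|W_a|$ and $|Y|\ge\Lambda^{-2T}|W_b|$ has a red shield with loss $\Lambda$. Define *$\Lambda$-blue* families in the same way. The *width* of such a family is $\Lambda^{-2T}\min_a|W_a|$.

The next recursion is modelled on the sparse-pair arguments of Erdős and Hajnal [8] and of Graham, Rödl and Ruciński [9].

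**Lemma 7.** Let $U\subseteq V$ with $|U|\ge\lambda R$. For some $\Lambda\ge\lambda$, the set $U$ contains a $\Lambda$-red or $\Lambda$-blue family of $Q$ sets with width at least $|U|/R$.

*Proof.* Put $R_0=\lambda^{2T}$ and $R_{i+1}=R_i^{2T+3}$. Since $2T+3\le Q^2$, we have $R_k\le R$. It therefore suffices to prove the following for $0\le i\le k$.

> If $|U|\ge\lambda R_i$, then $U$ contains a family of width at least $|U|/R_i$ that is either a $\Lambda$-red family of $Q$ sets for some $\Lambda\ge\lambda$, or a $\lambda$-blue family of $2^i$ sets.

For $i=0$, take the single set $U$. To pass from $i$ to $i+1$, put $\Lambda=\lambda R_i$. As $2Q\le\lambda^{2T}\le R_i$, we have
$$R_{i+1}\ge2Q\Lambda^{2T}R_i.$$
Split $U$ into $Q$ sets, each of size at least $|U|/(2Q)$. If they form a $\Lambda$-red family, we are done. Otherwise there are disjoint sets $X,Y\subseteq U$ that have no red shield with loss $\Lambda$ and satisfy
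$$|X|,|Y|\ge|U|R_i/R_{i+1}\ge\lambda R_i.$$

Apply the induction hypothesis to $X$ and to $Y$. If either gives a red family, we are done. Otherwise we get two $\lambda$-blue families of $2^i$ sets, with widths at least $|X|/R_i$ and $|Y|/R_i$.

Let $X_0\subseteq X$ and $Y_0\subseteq Y$ have sizes at least $|X|/R_i$ and $|Y|/R_i$. Both sizes are at least $\lambda$. A red shield on $(X_0,Y_0)$ with loss $\lambda$ would be a red shield on $(X,Y)$ with loss $\Lambda$, so there is none. By Lemma 5, $(X_0,Y_0)$ has a blue shield with loss $\lambda$. Hence the union of the two families is $\lambda$-blue, and its width is at least $|U|/R_{i+1}$. ∎

### 4.3 Few transversal cliques

**Proposition 8.** Let $U\subseteq V$ with $|U|\ge\lambda R$. There are a colour and random disjoint sets $U_1,\dots,U_Q\subseteq U$, each of size at least $|U|/R$, with the following property. Given these sets, choose $x_a\in U_a$ uniformly and independently. Then for every $H\subseteq\{1,\dots,Q\}$,
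$$\Pr\big(\{x_a:a\in H\}\text{ is a clique in that colour}\big)\le\kappa^{\binom{|H|}2}+T\varepsilon.$$
The probability is over both the sets and the vertices.

*Proof.* Start with the family $W_1,\dots,W_Q$ from Lemma 7. By symmetry, assume it is $\Lambda$-red. Write $N(x)$ for the red neighbourhood of $x$.

We shrink the sets in rounds $a=1,\dots,Q$. Round $a$ consists of the steps $(a,a+1),\dots,(a,Q)$, in this order. In step $(a,b)$, replace the current $a$th and $b$th sets by the random pair that Lemma 6 gives for them. At the end of round $a$, call the $a$th set $U_a$ and choose $x_a\in U_a$ uniformly. Later steps do not depend on $x_a$.

There are $T$ steps, and each shrinks a set by a factor of at most $\Lambda/\eta\le\Lambda^2$. So the hypothesis of Lemma 6 holds at every step, and $|U_a|\ge\Lambda^{-2T}|W_a|\ge|U|/R$.

**One round.** Fix $a<b\le Q+1$. Condition on the history just before step $(a,b)$, or just before the choice of $x_a$ if $b=Q+1$. Let $X$ be the current $a$th set. For $j\ge b$, let $Y_j$ be the current $j$th set and let $Y_j'$ be the $j$th set at the end of round $a$. We claim that, for all $J\subseteq\{b,\dots,Q\}$ and all $C,D\subseteq V$,
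$$\mathbb E\prod_{j\in J}\rho_{Y'_j}(D)\le\prod_{j\in J}\rho_{Y_j}(D)+(Q+1-b)\varepsilon\tag{6}$$
and
$$\mathbb E\left[\mathbf 1_C(x_a)\prod_{j\in J}\rho_{Y'_j}(D\cap N(x_a))\right]\le\kappa^{|J|}\rho_X(C)\prod_{j\in J}\rho_{Y_j}(D)+(Q+1-b)\varepsilon.\tag{7}$$

We use downward induction on $b$. For $b=Q+1$, (6) is trivial and (7) says $\mu_X(C)\le\rho_X(C)$.

Let $b\le Q$, and condition also on the outcome $(X',Y_b')$ of step $(a,b)$. Applying the induction hypothesis and then (4) proves (6). It also proves (7) when $b\notin J$.

Suppose $b\in J$. Put
$$\delta=d_{\rm red}(C\cap X',D\cap Y_b'),\qquad\Pi=\kappa^{|J|-1}\prod_{j\in J\setminus\{b\}}\rho_{Y_j}(D)\le1.$$
We show that, given $(X',Y_b')$, the left side of (7) is at most
$$\Pi\,\rho_{X'}(C)\rho_{Y_b'}(D)\,\frac{2+\delta^{1/3}}3+(Q-b)\varepsilon.\tag{8}$$
This is clear if $D\cap Y'_b$ is empty. Otherwise choose $y\in D\cap Y_b'$ uniformly, independently of the rest of the process. Since $z^{1/3}\le(2+z)/3$ for $z\ge0$,
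$$\mathbf 1_C(x_a)\,\rho_{Y_b'}(D\cap N(x_a))\le\rho_{Y_b'}(D)\,\frac{2\cdot\mathbf 1_C(x_a)+\mathbb E_y\mathbf 1_{C\cap N(y)}(x_a)}3.$$
Apply the induction hypothesis for $J\setminus\{b\}$ to the set $C$ and to each set $C\cap N(y)$. By concavity,
$$\mathbb E_y\,\rho_{X'}(C\cap N(y))\le\rho_{X'}(C)\,\delta^{1/3}.$$
This gives (8). Averaging (8) over $(X',Y_b')$ and using (5) proves (7).

**All rounds.** Condition on the history before round $a$, and let $Y_a,\dots,Y_Q$ be the current sets. We claim that, for all $H\subseteq\{a,\dots,Q\}$ and all $D\subseteq V$,
$$\Pr\big(\{x_j:j\in H\}\text{ is a red clique inside }D\big)\le\kappa^{\binom{|H|}2}\prod_{j\in H}\rho_{Y_j}(D)+\binom{Q+1-a}2\varepsilon.$$
Use downward induction on $a$, the case $a=Q+1$ being trivial. Condition on the outcome of round $a$, including $x_a$.

- If $a\notin H$, apply the induction hypothesis to $H$ and $D$. Then apply (6) with $b=a+1$.
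- If $a\in H$, the event requires $x_a\in D$. Apply the induction hypothesis to $H\setminus\{a\}$ and $D\cap N(x_a)$. Then apply (7) with $b=a+1$, $C=D$ and $J=H\setminus\{a\}$.

This proves the claim. Taking $a=1$ and $D=V$ proves the proposition. ∎

### 4.4 Iteration

Let $\ell\ge1$ be an integer, and now take
$$h=1+\lceil50\log(4Q^\ell)\rceil,\qquad\varepsilon=Q^{-2}(4Q^\ell)^{-h},\qquad P=2\lambda R.$$
These choices give
$$\kappa^{\binom h2}+T\varepsilon\le2(4Q^\ell)^{-h}.\tag{9}$$
A *red $i$-block* is a set of $Q^i$ vertices in which every red clique has at most $h^i$ vertices. Blue $i$-blocks are defined in the same way.

**Lemma 9.** For $0\le i,j\le\ell$, every set of at least $P^{i+j}$ vertices contains a red $i$-block or a blue $j$-block.

*Proof.* We use induction on $i+j$. If $i=0$ or $j=0$, a single vertex suffices.

Otherwise, suppose that $|U|\ge P^{i+j}$ and that $U$ contains neither block. By induction, every subset of $U$ of size at least $P^{i+j-1}$ contains both a red $(i-1)$-block and a blue $(j-1)$-block.

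Apply Proposition 8 to $U$. By symmetry, assume its colour is red. Each $U_a$ has at least $2P^{i+j-1}$ vertices, so we can greedily cover at least half of it by disjoint red $(i-1)$-blocks. Choose one of these blocks, $S_a$, uniformly at random, independently for different $a$. Given $U_1,\dots,U_Q$, each vertex of $U_a$ lies in $S_a$ with probability at most $2Q^{i-1}/|U_a|$.

By Proposition 8 and (9), the expected number of red $h$-cliques whose vertices lie in $h$ distinct sets $S_a$ is at most
$$Q^h(2Q^{i-1})^h\cdot2(4Q^\ell)^{-h}\le2^{1-h}<1.$$
Fix an outcome with no such clique. Every red clique in $S_1\cup\dots\cup S_Q$ then meets fewer than $h$ of the sets, each in at most $h^{i-1}$ vertices. The union is therefore a red $i$-block, a contradiction. ∎

To finish, put $u=\log\log n$ and choose
$$k=\left\lfloor\frac{\sqrt u}2\right\rfloor,\qquad\ell=\left\lfloor\frac{\log r}{3\log\log r}\right\rfloor.$$
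For large $n$ we have $k\ge2$ and $\ell\ge1$. Since $u\le\log r$ and $h=O(k\ell)$, we also have $h\le\log^2r$. Hence $h^\ell\le r^{2/3}<r$.

It remains to check that $n\ge P^{2\ell}$. For large $n$,
$$\log\lambda=O(h^2),\qquad\ell h^2\le\log^5r\le(\log n)^{1/2},\qquad Q^{2k+2}\le2^{u/2+\sqrt u}\le(\log n)^{2/5}.$$
Therefore
$$\log P^{2\ell}=O(\ell h^2Q^{2k+2})=O((\log n)^{9/10}),$$
which is less than $\log n$ for large $n$.

By Lemma 9 with $i=j=\ell$, every $n$-vertex graph has a set of $Q^\ell$ vertices that contains no clique of size $r$ or contains no independent set of size $r$. Thus
$$m(n,r)>Q^\ell=2^{k\ell}\ge\exp\left(c\sqrt{\log\log n}\,\frac{\log r}{\log\log r}\right).$$
This proves Theorem 2. ∎
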